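\documentclass{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Cx}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\id}{\mathrm{id}}
\newcommand{\IP}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The null Penrose inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the null Penrose inequality in four spacetime dimensions. If a weakly outer trapped sphere $S$ is joined to past null infinity by a smooth null hypersurface along which the dominant energy condition holds, then the Bondi energy is at least $\sqrt{|S|/16\pi}$. No symmetry, smallness or convexity is assumed, and equality forces the hypersurface to be isometric to one in the Schwarzschild spacetime. This follows from a sharp inequality for spheres that need not be trapped, which also yields Penrose's 1973 inequality for collapsing shells. In place of a curvature flow, the proof compares each generator with a null geodesic of a Taub--NUT metric, selected by a nonlinear Cauchy--Riemann equation.
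\end{abstract}

\maketitle

\section{Main results}

Let $S$ be a spacelike sphere in a four dimensional spacetime, and suppose that the light rays leaving $S$ orthogonally, outward and to the past, form a smooth null hypersurface $\Omega$ which reaches null infinity. Write $E$ for the Bondi energy of $\Omega$, and $\theta_\ell$ for the future outward null expansion of $S$, normalized as in Section~\ref{sec:def}. Under the dominant energy condition, we prove (Theorem~\ref{main}) that
\begin{equation}\label{eq:main}
16\pi E+\int_S\theta_\ell\,dA\;\geq\;\sqrt{16\pi|S|}.
\end{equation}
If equality holds, then $\Omega$ is isometric to a null hypersurface issuing from a Schwarzschild horizon (Theorem~\ref{rigid}).

When $\theta_\ell\le0$, this gives the null Penrose inequality $E\ge\sqrt{|S|/16\pi}$ (Corollary~\ref{penrose}). In Minkowski spacetime $E=0$, and \eqref{eq:main} is the inequality which Penrose conjectured for a collapsing shell (Corollary~\ref{shell}). In the Schwarzschild spacetime it is the inequality conjectured by Brendle and Wang (Corollary~\ref{bw}).

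The proof starts from a flux formula, which bounds the left side of \eqref{eq:main} from below in terms of an arbitrary test field on $\Omega$ (Proposition~\ref{flux}). We insert an explicit family of test fields, parametrized by a complex number $c$ and a vector field $v$ on the sphere at infinity. The resulting bound is at least $\sqrt{16\pi|S|}$, up to two remainders. The first has a favorable sign because the generators have no focal points. The second has a favorable sign when $(v,c)$ solves a first order elliptic equation on $\Sp$, and we solve that equation by degree theory.

\section{The Penrose inequality - history and earlier approaches}

Penrose \cite{P} argued from cosmic censorship that the mass of a spacetime controls the area of a trapped surface. In the time symmetric case this was proved by Huisken and Ilmanen \cite{HI}, using the inverse mean curvature flow, and by Bray \cite{B}. Removing time symmetry has motivated much of the later work on the flow, including its spacetime variants \cite{BHMS,D}. Drugan, Lee and Wheeler \cite[Section 2]{DLW} record the full inequality as open in their study of solitons for the flow. It has a spacelike form, involving the ADM mass, and a null form, involving the Bondi mass; see the survey \cite{M}. This paper concerns the null form. We do not treat the spacelike form, or null hypersurfaces with caustics.

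Penrose's original test case was a shell of null dust collapsing in Minkowski spacetime. The resulting inequality reduces to Minkowski's inequality for convex surfaces when $S$ lies in a hyperplane. It was proved for sections of a light cone by Tod \cite{T}, and for further classes of surfaces by Mars and Soria \cite{MS1} and by Brendle and Wang \cite{BW}. A general proof proposed by Gibbons \cite{G} contains an error, which is explained in \cite{M}. Minkowski's inequality in $\R^3$ has recently been extended in a different direction, to nonconvex surfaces \cite{LL}.

For general spacetimes, Ludvigsen and Vickers \cite{LV} proposed a monotonicity argument along $\Omega$, in which Bergqvist \cite{Be} found a gap. The basic difficulty is that the foliations which give monotonicity need not become round at infinity, so the limit need not be a Bondi energy; see \cite{MS3}. Sauter \cite{S} proved the inequality for shear free vacuum hypersurfaces. Alexakis \cite{A} and Le \cite{L} treated perturbations of the Schwarzschild spacetime, and Roesch \cite{R} proved the inequality when $\Omega$ admits a foliation satisfying two convexity conditions. We know of no earlier proof in general, even for shells.

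Our argument uses no flow. Like the rigidity theorem for closed solitons in \cite{DLW}, which rests on the Hsiung--Minkowski formulas, it combines an integral identity with a pointwise inequality. For the zero test field, our flux formula is the monotonicity formula of \cite{LV,Be}; see also \cite{CP}. The idea of introducing an auxiliary field which becomes the static Killing field in the case of equality appears in the work of Bray and Khuri \cite{BK}. Fixing the sign of a two-form by solving an inhomogeneous Cauchy--Riemann equation is a device familiar from Gromov \cite{Gr}.

\section{Definitions and a flat example}\label{sec:def}

Let $(M^4,g)$ be a smooth Lorentzian manifold of signature $(-,+,+,+)$ with Einstein tensor $G$. Let $\Omega\cong[0,\infty)\times\Sp$ be a smooth immersed null hypersurface. We assume that $k=\partial_r$ is null with $\nabla_kk=0$, where $r$ is the first coordinate. A dot denotes $\partial_r$, or the Lie derivative along $k$. The spheres $S_r=\{r\}\times\Sp$ are spacelike, with metric $\gamma$, area form $dA$ and Gauss curvature $K$. We put $S=S_0$.

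Let $\ell$ be the null normal of $S_r$ with $\IP k\ell=2$, and let $\theta_\ell=\dv_{S_r}\ell$. In the physical picture both $k$ and $\ell$ point outward, $k$ to the past and $\ell$ to the future. The shape operator $\chi$ and the one-form $\zeta$ are defined by
\[
\nabla_Zk=\chi Z-\zeta(Z)\,k,\qquad Z\in TS_r.
\]
Thus $\chi=\frac12\gamma^{-1}\dot\gamma$. We write $\theta=\tr\chi$.

\begin{definition}[\textbf{Admissible null hypersurfaces}]\label{adm}
We call $\Omega$ \emph{admissible} if the following conditions hold. Norms are taken with respect to the unit round metric $\mathring\gamma$.
\begin{enumerate}
\item[(A1)] $r^{-2}\gamma\to\mathring\gamma$ and $\|\partial_r(r^{-2}\gamma)\|_{C^1(\Sp)}=O(r^{-2})$ as $r\to\infty$.
\item[(A2)] $\zeta\to0$ and $r\theta_\ell\to2$ uniformly as $r\to\infty$.
\item[(A3)] $G(k,V)\ge0$ along $\Omega$ for every null vector $V$ with $\IP kV<0$.
\end{enumerate}
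The \emph{Bondi energy} of $\Omega$ is the limit of the Hawking mass,
\[
E=\lim_{r\to\infty}\sqrt{\frac{|S_r|}{16\pi}}\left(1-\frac1{16\pi}\int_{S_r}\theta\,\theta_\ell\,dA\right).
\]
\end{definition}

Condition (A3) follows from the dominant energy condition, and by continuity it gives
\[
\phi:=\tfrac12G(k,k)\ge0.
\]
Conditions (A1) and (A2) follow from the usual Bondi--Sachs expansions at a smooth cut of null infinity. Scaling $k$ so that the limit metric is round amounts to choosing an observer at infinity, and $E$ is the energy measured by that observer; see \cite{MS2}.

We use the standard null constraint equations (see \cite{S,MS2}). In our conventions they read
\begin{align}
\partial_r(\theta\,dA)&=\big(2\det\chi-G(k,k)\big)\,dA,\label{c1}\\
\partial_r(\zeta\otimes dA)&=\big(\dv\chi-d\theta-G(k,\cdot)\big)\otimes dA,\label{c2}\\
\partial_r(\theta_\ell\,dA)&=\big(2K+2\dv\zeta-2|\zeta|^2+G(k,\ell)\big)\,dA.\label{c3}
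\end{align}

\subsection{Complex notation}

We regard $T\Sp$ as a Hermitian line bundle, with the Levi-Civita connection $D$ of $\mathring\gamma$. In a local unit frame, a vector is a complex number and a real endomorphism $\alpha$ of $T\Sp$ is a complex one-form. Products such as $\bar YZ$ and $\bar Y\alpha$ do not depend on the frame. The symbol $D\alpha$ denotes the covariant exterior derivative. We identify two-forms with functions by means of the round area form, which is also the measure in all integrals $\int_{\Sp}$.

The pairing
\[
[\alpha_1,\alpha_2]=\tfrac i2\,\alpha_1\wedge\bar\alpha_2
\]
is Hermitian and indefinite. It satisfies $[\alpha,\alpha]=-[\bar\alpha,\bar\alpha]=\det\alpha$ and $[\alpha,\bar\alpha]=0$. For vectors $Y,Z$ and a real one-form $\eta$, we have
\begin{equation}\label{rules}
\re[Y\eta,\alpha]=\tfrac12\,\eta\wedge\im(\bar Y\alpha),\qquad
\re(\bar Y\alpha)\wedge\im(\bar Z\alpha)=\re(\bar YZ)\det\alpha.
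\end{equation}
Since $D(\id)=0$ and $D(DZ)=-iZ$, Stokes' theorem gives, for $Z\in W^{1,2}$ and $\alpha\in C^1$,
\begin{equation}\label{stokes}
\int_{\Sp}\im(\bar Z\,D\alpha)=-2\int_{\Sp}\re[\alpha,DZ],\qquad
\int_{\Sp}[DZ,\id]=0,\qquad
\int_{\Sp}\det DZ=\frac12\int_{\Sp}|Z|^2.
\end{equation}

\subsection{The Jacobi coframe}

From now on $\Omega$ is admissible. By (A1), $\chi=r^{-1}\id+O(r^{-2})$ in $C^1(\Sp)$. Hence the linear equation $\dot e=e\circ\chi$ has a unique solution with $r^{-1}e\to\id$. This solution is $C^1$ in the angular variables, and
\begin{equation}\label{ebound}
|e-(1+r)\id|+(1+r)\,|\dot e-\id|+|De|\le C.
\end{equation}
The metric $\gamma(e^{-1}\cdot,e^{-1}\cdot)$ is independent of $r$, so it equals $\mathring\gamma$. Thus $e$ is an orthonormal coframe of $S_r$, and $dA=\lambda^2$ with $\lambda=\sqrt{\det e}$. Since $\chi$ is symmetric, $\dot e=\frac\theta2e+\sigma\bar e$, where $\theta=2\dot\lambda/\lambda$ and $\sigma$ is the complex shear. Then $\det\chi=\frac14\theta^2-|\sigma|^2$, and \eqref{c1} gives
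\begin{equation}\label{ray}
\ddot\lambda=-(|\sigma|^2+\phi)\,\lambda,\qquad[\ddot e,e]=-\phi\lambda^2.
\end{equation}

On each generator $\lambda-r$ is concave and bounded. It therefore increases to a limit $r_0$, and $r(\dot\lambda-1)\to0$. It follows that
\begin{equation}\label{r0}
r^2\Big(\frac2r-\theta\Big)\to2r_0,\qquad\int_0^\infty\phi\lambda^2\,dr\le C.
\end{equation}
The quantities in these limits are uniformly bounded, so the limits may be integrated over $\Sp$.

\begin{lemma}[\textbf{A formula for the Bondi energy}]\label{bondi}
The limit $E$ exists in $(-\infty,\infty]$, and
\[
16\pi E=\int_{\Sp}2r_0+\lim_{r\to\infty}\Big(8\pi r-\int_{S_r}\theta_\ell\,dA\Big).
\]
\end{lemma}

\begin{proof}
The expression in parentheses is nondecreasing, by \eqref{c3}, (A3) and the Gauss--Bonnet theorem. Let $r_1$ be the mean value of $r_0$. The area radius of $S_r$ is $r_A=r+r_1+o(1)$, and $16\pi$ times the Hawking mass equals
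\[
8\pi r_A-\int_{S_r}\theta_\ell\,dA-\int_{\Sp}\big(\tfrac12r_A\theta-1\big)\theta_\ell\lambda^2.
\]
The last integrand converges boundedly to $2(r_1-r_0)$, whose integral vanishes.
\end{proof}

\begin{example}[\textbf{Convex null hypersurfaces in Minkowski spacetime}]\label{flat}
Let $S\subset\R^{3,1}$ be a closed connected spacelike surface with a null normal $k=(-1,\omega)$, $|\omega|=1$, for which $\chi>0$. Since $|d\omega(Z)|=|\chi Z|$, the map $\omega:S\to\Sp$ is a covering, hence a diffeomorphism. The metric of $S_r$ is $Z\mapsto|Z+r\chi Z|^2$, with the right side computed on $S$. This gives (A1), and (A3) is trivial.

The restriction of $dt$ to $S_r$ does not depend on $r$, and
\[
\partial_t=\tfrac12\ell-\tfrac12(1+|\nabla t|^2)\,k-\nabla t,
\]
where $\nabla t$ is the gradient on $S_r$. Differentiating $\IP k{\partial_t}=1$ and using $\dv_{S_r}\partial_t=0$, we find
\begin{equation}\label{flatformula}
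\zeta=-dt\circ\chi,\qquad\theta_\ell=(1+|\nabla t|^2)\,\theta+2\Delta_\gamma t.
\end{equation}
This gives (A2), as well as $\int_{S_r}\theta_\ell\,dA=\int_{\Sp}2\lambda\dot\lambda+o(1)=\int_{\Sp}2(r+r_0)+o(1)$. Hence $E=0$.
\end{example}

\section{A flux formula}

A \emph{test field} is a continuous family $Y(r)$ of vector fields on $\Sp$ with $Y=O(r^{-3})$. It determines the real one-forms
\[
\xi(r)=\int_0^r\re(\bar Ye)\,dr,
\]
which are bounded, and the vector fields $X$ on $S_r$ that are $\gamma$-dual to $\xi$. The vector
\[
V=-\ell+2X+|X|^2k
\]
is null and satisfies $\IP kV=-2$. We define a function on $\Sp$ and a nonnegative number by
\begin{align*}
F&=2r_0-\int_0^\infty\Big(\tfrac12|Y|^2\lambda^2+2\,\xi\wedge\im(\bar Y\dot e)+2\im(\bar Y\,De)\Big)\,dr,\\
\mathcal D&=\int_0^\infty\!\!\int_{S_r}\Big(G(k,V)+2\big|\zeta^\sharp-\tfrac12\dot X\big|_\gamma^2\Big)\,dA\,dr.
\end{align*}

\begin{proposition}[\textbf{Flux formula}]\label{flux}
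For every test field,
\[
16\pi E+\int_S\theta_\ell\,dA=\int_{\Sp}F+\mathcal D.
\]
\end{proposition}

\begin{proof}
Consider
\[
P(r)=\int_{S_r}\big(\theta_\ell+2\zeta(X)+\theta|X|^2\big)\,dA.
\]
The terms containing $X$ vanish at $r=0$, and their integrals tend to zero as $r\to\infty$. The vector dual to $\dot\xi$ is $Z=e^{-1}Y$. Hence $\dot X=Z-2\chi X$ and $\partial_r|X|^2=2\IP X{Z-\chi X}$. By \eqref{c1}--\eqref{c3},
\begin{align*}
\dot P=8\pi+\int_{S_r}\Big(&-G(k,V)-2|\zeta|^2+2\zeta(\dot X)+2(\dv\chi-d\theta)(X)\\
&+2\det\chi\,|X|^2+2\theta\IP X{Z-\chi X}\Big)\,dA.
\end{align*}
We complete the square in $\zeta$, which produces the term $\frac12|Z-2\chi X|^2$. Outside the square, the terms quadratic in $X$ then cancel, because $\chi^2-\theta\chi+\det\chi=0$. We are left with
\begin{align*}
\dot P=8\pi&-\int_{S_r}\Big(G(k,V)+2\big|\zeta^\sharp-\tfrac12\dot X\big|^2\Big)\,dA\\
&+\int_{S_r}\Big(\tfrac12|Z|^2+2\IP X{(\theta-\chi)Z}+2(\dv\chi-d\theta)(X)\Big)\,dA.
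\end{align*}
In terms of the coframe, $|Z|^2dA=|Y|^2\lambda^2$ and $\IP X{(\theta-\chi)Z}\,dA=\xi\wedge\im(\bar Y\dot e)$.

For the last term, note that $e$ carries the Levi-Civita connection of $\gamma$ to a connection $D+i\beta$, where $\beta$ is a real one-form. There is no torsion, so $De+i\beta\wedge e=0$, and \eqref{ebound} gives $\beta=O(r^{-1})$. Differentiating in $r$, we get $(D+i\beta\wedge)\dot e=-i\dot\beta\wedge e$. The left side is the covariant exterior derivative of $\chi$, which in an orthonormal frame equals
\[
\big((\nabla_1\chi_{21}-\nabla_2\chi_{11})+i(\nabla_1\chi_{22}-\nabla_2\chi_{12})\big)\,dA=-i(q_1+iq_2)\,dA,\qquad q=\dv\chi-d\theta.
\]
Hence $(q_1+iq_2)\,dA=\dot\beta\wedge e$, and
\[
q(X)\,dA=\dot\beta\wedge\xi=\partial_r(\beta\wedge\xi)-\re(\bar Y\,\beta\wedge e)=\partial_r(\beta\wedge\xi)+\im(\bar Y\,De).
\]
The form $\beta\wedge\xi$ vanishes at $r=0$ and at infinity. We integrate in $r$ and apply Lemma~\ref{bondi}.
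\end{proof}

\section{Comparison with Taub--NUT geodesics}

\subsection{Construction of the test fields}

Fix $c\in\Cx$ with $R=\re c>0$, and put $\mu=c^2/R$ and $\delta=|c|^2/2R$. For $x\ge0$, let
\[
\varrho=c+x,\qquad W=1-\re\frac\mu\varrho=\frac{x(x+2\delta)}{|\varrho|^2},\qquad h=\frac W{|\varrho|^2},\qquad y=\frac\mu{\varrho^3}.
\]
A prime denotes $d/dx$.

\begin{lemma}[\textbf{Properties of the potential}]\label{potential}
We have $y\varrho=W'+2i(\im c)h$ and $y=\bar\varrho h'+2h$. The function $b=h^{-1/2}$ satisfies $b''>0$ on $(0,\infty)$.
\end{lemma}

\begin{proof}
Clearly $W'=\re(y\varrho)$. From $c\bar\varrho=|c|^2+cx$ we get $\im(\mu\bar\varrho^2)=2(\im c)\,x(x+2\delta)$, which proves the first identity. The second follows by substituting $W=|\varrho|^2h$.

Put $\hat x=x+\delta$ and $Q=\hat x^2-\delta^2$. Then $|\varrho|^2=Q+2(R-\delta)\hat x+2\delta^2$ and $b=|\varrho|^2Q^{-1/2}$. The second derivatives of $Q^{1/2}$, $\hat xQ^{-1/2}$ and $Q^{-1/2}$ are $-\delta^2Q^{-3/2}$, $3\delta^2\hat xQ^{-5/2}$ and $(2\hat x^2+\delta^2)Q^{-5/2}$. Therefore $b''=3\delta^2|\varrho|^2Q^{-5/2}$.
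\end{proof}

Let $L_c=\min b>0$. Given $v\in T\Sp$ with length $L=|v|<L_c$, we solve
\begin{equation}\label{ode}
\dot x=\sqrt{1-L^2h(x)},\qquad x(0)=0,
\end{equation}
and regard $\varrho,W,h,y$ as functions of $r$ on the generator over the base point of $v$. Our test field on this generator is
\[
Y=yv.
\]

\begin{remark}
Equation \eqref{ode} is the radial equation for a null geodesic which leaves the horizon of the Taub--NUT metric \cite{NTU} with complex mass $\mu/2$. For real $c$ this is the Schwarzschild metric, and $L$ is the impact parameter. The field $Y$ is a component of the covariant derivative of the stationary Killing field. This explains the formulas, but it is not used in the proof of Theorem~\ref{main}.
\end{remark}

We introduce
\[
n=\varrho\dot x,\qquad\kappa=\frac{\dot n}n,\qquad a=\frac{|n|^2}W=\frac{\dot x^2}h=b^2-L^2.
\]
Since $\ddot x=-\frac12L^2h'$ and $\im\kappa=-(\im c)\dot x/|\varrho|^2$, Lemma~\ref{potential} gives
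\begin{equation}\label{model}
\dot n=1-\tfrac12L^2\bar y,\qquad yn=\dot W-W(\kappa-\bar\kappa),\qquad\dot y=-\frac{3y\dot x}\varrho.
\end{equation}
We also need the two numbers
\[
T=\lim_{r\to\infty}(r-x)=\int_0^\infty\Big(\frac1{\sqrt{1-L^2h}}-1\Big)dx,\qquad
I=\int_0^\infty\frac{dr}a=\int_0^\infty\frac{h\,dx}{(1-L^2h)^{3/2}}.
\]
They are smooth in $(L^2,c)$, and $\partial T/\partial L=IL$. Since $1-L_c^2h$ has a double zero, $T\to\infty$ as $L\to L_c$. Consequently
\begin{equation}\label{z}
z=\sqrt{2T}\,\frac v{|v|}
\end{equation}
defines a diffeomorphism $v\mapsto z$ from the disc $\{|v|<L_c\}$ onto the whole tangent plane, depending smoothly on $c$. Its differential $J$ has radial eigenvalue $IL/|z|$ and angular eigenvalue $|z|/L$. In particular $\det J=I$. The map commutes with rotations, so $Dz=J\,Dv$ for vector fields.

Finally, we define a real one-form $p$ and endomorphisms $U$, $U_*$ and $\Gamma$ by
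\begin{equation}\label{U}
p(r)=-\int_r^\infty\im(\dot{\bar Y}e)\,dr,\qquad U=\dot ne-n\dot e+ivp,\qquad U_*=\frac1I\int_0^\infty\frac Ua\,dr,\qquad\Gamma=JU_*.
\end{equation}
These depend on the value of $v$ at one point, and not on its derivatives. Locally uniformly in $(v,c)$, as $r\to\infty$,
\begin{equation}\label{asym}
n=r+c-T+o(1),\quad Y=O(r^{-3}),\quad p=O(r^{-2}),\quad U=O(1),\quad a^{-1}=O(r^{-2}).
\end{equation}
Near $r=0$ we have $a^{-1}=O(r)$.

\subsection{Proof of the inequality}

\begin{theorem}[\textbf{Energy, expansion and area}]\label{main}
Every admissible null hypersurface satisfies
\[
16\pi E+\int_S\theta_\ell\,dA\ge\sqrt{16\pi|S|}.
\]
\end{theorem}

We may assume that $E$ is finite. The proof has three parts. We evaluate $\int F$ on the test fields above, determine the sign of the remainder along each generator, and then choose $v$ and $c$.

\subsubsection*{{\bf Part 1:} Evaluating the flux}

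\begin{lemma}[\textbf{Comparison identity}]\label{identity}
Let $v\in W^{1,4}$ be a vector field on $\Sp$ with $|v|<L_c$ everywhere, and let $Y=yv$. Then
\[
\int_{\Sp}F=\frac{|S|+4\pi|c|^2}R+2\int_{\Sp}\int_0^\infty\Big(W\phi\lambda^2-\frac{\det(U-Dv)}a\Big)\,dr.
\]
\end{lemma}

\begin{proof}
We expand $\det(U-Dv)=\det U-2\re[U,Dv]+\det Dv$ and treat the three terms in turn. Put $U_0=\dot ne-n\dot e$ and $w_0=We/\bar n$. Then $U_0/a=W(\kappa e-\dot e)/\bar n$, and the conjugate of the second identity in \eqref{model} gives
\begin{equation}\label{w0}
\frac{U_0}a=\bar ye-\dot w_0,\qquad w_0(0)=0,\qquad w_0(\infty)=\id.
\end{equation}

\textbf{Step A.} We compute $\int a^{-1}\det U\,dr$ on one generator. Write $\Lambda=\lambda^2$. The endomorphism $ivp$ has rank at most one, so \eqref{rules} and \eqref{w0} give
\[
\frac{\det U}a=\frac{\det U_0}a-p\wedge\partial_r\big(\xi-\re(\bar vw_0)\big).
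\]
We integrate the last term by parts. There is no boundary contribution, and two terms result. For the first, \eqref{rules} gives
$\partial_r(\xi\wedge\im(\bar Ye))=|Y|^2\Lambda+\xi\wedge\dot p+\xi\wedge\im(\bar Y\dot e)$, so that
\[
\int_0^\infty\dot p\wedge\xi\,dr=\int_0^\infty\big(|Y|^2\Lambda+\xi\wedge\im(\bar Y\dot e)\big)\,dr.
\]
For the second, \eqref{rules} and \eqref{model} give
\[
-\dot p\wedge\re(\bar vw_0)=\re\Big(\frac{W\bar v\dot Y}{\bar n}\Big)\Lambda=-3L^2h\,(\re y)\,\Lambda.
\]
Moreover, by \eqref{ray},
\[
\frac{2\det U_0}a=2W\big(|\tfrac\theta2-\kappa|^2-|\sigma|^2\big)\Lambda
=W\ddot\Lambda-2W(\re\kappa)\dot\Lambda+2W|\kappa|^2\Lambda+2W\phi\Lambda.
\]
Adding these up, we obtain
\begin{equation}\label{stepA}
2\int_0^\infty\frac{\det U}a\,dr=\int_0^\infty\Big(\tfrac12|Y|^2\Lambda+2\,\xi\wedge\im(\bar Y\dot e)+2W\phi\Lambda+\Theta\Big)\,dr,
\end{equation}
where
\[
\Theta=W\ddot\Lambda-2W(\re\kappa)\dot\Lambda+\big(2W|\kappa|^2+\tfrac32|Y|^2-6L^2h\re y\big)\Lambda.
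\]

We claim that $\Theta$ is a derivative. Let $B=\dot W+2W\re\kappa$, which equals $yn+2W\kappa$ by \eqref{model}. The same identities give
\[
\dot yn=-3y\dot x^2,\qquad 2\dot W\kappa-2W\kappa^2=2y\dot n-2W|\kappa|^2,\qquad\frac{2W\ddot n}n=3L^2h\bar y.
\]
Therefore
\[
\dot B=3y(\dot n-\dot x^2)+3L^2h\bar y-2W|\kappa|^2=6L^2h\re y-\tfrac32|Y|^2-2W|\kappa|^2,
\]
and so $\Theta=\partial_r(W\dot\Lambda-B\Lambda)$.

At $r=0$ we have $W=0$ and $B=1/R$. At infinity, $r^2\dot W\to\re\mu$ and $\kappa=r^{-1}-(c-T)r^{-2}+o(r^{-2})$. With \eqref{r0}, this shows that
\[
W\dot\Lambda-B\Lambda=\Lambda\big(W(\theta-2\re\kappa)-\dot W\big)\longrightarrow2(R-T-r_0)-\re\mu.
\]
Since $2R-\re\mu=|c|^2/R$, we conclude that
\begin{equation}\label{Theta}
\int_0^\infty\Theta\,dr=\frac{\Lambda(0)+|c|^2}R-2T-2r_0.
\end{equation}

\textbf{Step B.} We turn to the mixed term. Differentiating $r=\int_0^x(1-L^2h)^{-1/2}dx$ along $\Sp$ at fixed $r$, we find that the angular differential of $x$ is $\dot x\,\eta$, where
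\[
\eta=-\re(\bar vDv)\int_0^r\frac{dr}a.
\]
Hence $DY=yDv+\dot Y\eta$. By \eqref{rules} and an integration by parts,
\[
\int_0^\infty\re[\dot Y\eta,e]\,dr=\frac12\int_0^\infty\eta\wedge\dot p\,dr
=\frac12\int_0^\infty\frac{\re(\bar vDv)\wedge p}a\,dr=\int_0^\infty\frac{\re[ivp,Dv]}a\,dr.
\]
On the other hand, \eqref{w0} gives
\begin{equation}\label{mean}
IU_*=\int_0^\infty\Big(\bar ye+\frac{ivp}a\Big)dr-\id.
\end{equation}
Thus $\int_0^\infty\re[e,DY]\,dr=\re[IU_*+\id,Dv]$. The first two identities in \eqref{stokes} now yield
\begin{equation}\label{stepB}
-4\int_{\Sp}\int_0^\infty\frac{\re[U,Dv]}a\,dr=2\int_{\Sp}\int_0^\infty\im(\bar Y\,De)\,dr.
\end{equation}

\textbf{Step C.} By \eqref{z} and the last identity in \eqref{stokes},
\begin{equation}\label{stepC}
2\int_{\Sp}\int_0^\infty\frac{\det Dv}a\,dr=2\int_{\Sp}\det Dz=\int_{\Sp}|z|^2=2\int_{\Sp}T.
\end{equation}
We insert \eqref{Theta} into \eqref{stepA}, integrate over $\Sp$, and add \eqref{stepB} and \eqref{stepC}. The terms containing $T$ cancel, and the lemma follows from the definition of $F$.
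\end{proof}

Since $U_*$ is the mean value of $U$ for the weight $1/a$, we have
\[
\int_0^\infty\frac{\det(U-Dv)}a\,dr=\int_0^\infty\frac{\det(U-U_*)}a\,dr+I\det(U_*-Dv).
\]
The last term equals $\det(\Gamma-Dz)$. Lemma~\ref{identity} therefore takes the form
\begin{equation}\label{split}
\int_{\Sp}F=\frac{|S|+4\pi|c|^2}R+2\int_{\Sp}N-2\int_{\Sp}\det(Dz-\Gamma),
\end{equation}
where
\[
N=\int_0^\infty\Big(W\phi\lambda^2-\frac{\det(U-U_*)}a\Big)\,dr.
\]

\subsubsection*{{\bf Part 2:} An inequality along each generator}

\begin{lemma}[\textbf{Sign of the radial remainder}]\label{radial}
For every $c$ and every $v$ with $|v|<L_c$, we have $N\ge0$. If $N=0$, then $U\equiv U_*$ and $\phi\equiv0$ on the generator.
\end{lemma}

\begin{proof}
\textbf{Step A.} We first prove a weighted index inequality. Let $j=\sqrt a=b\dot x$. From $j^2=b^2-L^2$ we get $\partial_rj=b'$. Hence
\[
\mathcal V:=\frac{\partial_r^2j}j=\frac{b''}b>0
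\]
by Lemma~\ref{potential}. Let $f$ be a smooth complex function on $[0,\infty)$ with $f=O(r^2)$ at $0$, and $f=O(r^{-1})$, $\dot f=O(r^{-2})$ at infinity. Put $u=jf$. For any positive function $\psi$,
\[
\Big|\dot u-\frac{\dot\psi}\psi u\Big|^2=|\dot u|^2+\frac{\ddot\psi}\psi|u|^2-\partial_r\Big(\frac{\dot\psi}\psi|u|^2\Big).
\]
We take $\psi=j$, for which the left side is $a|\dot f|^2$, and subtract the same identity for $\psi=\lambda$. In both cases $\dot\psi/\psi=O(r^{-1})$ at each end, so the boundary terms vanish. By \eqref{ray},
\begin{equation}\label{index}
\int_0^\infty a\big(|\dot f|^2-|\sigma|^2|f|^2\big)\,dr\ge\int_0^\infty(\mathcal V+\phi)\,a|f|^2\,dr.
\end{equation}

\textbf{Step B.} We have $\ddot n=-\frac12v\dot{\bar Y}$ and $iv\dot p=\frac12v(\dot{\bar Y}e-\dot Y\bar e)$. Hence, by \eqref{model} and \eqref{ray},
\begin{equation}\label{Udot}
\dot U=-n\Big(\ddot e-\frac{3\mu v^2}{2\varrho^5}\,\bar e\Big),\qquad[\dot U,e]=n\phi\lambda^2.
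\end{equation}
Let $w(r)=\int_0^ra^{-1}(U-U_*)\,dr$. Then $w=O(r^2)$ at $0$. By the definition of $U_*$, also $w=O(r^{-1})$ at infinity. The normalized coframe $\varepsilon=e/\lambda$ satisfies $\det\varepsilon=1$ and $\dot\varepsilon=\sigma\bar\varepsilon$. We decompose
\[
w=w_++w_-,\qquad w_+=f_+\varepsilon,\qquad w_-=f_-\bar\varepsilon.
\]
Since $\varepsilon$ is bounded and $\sigma=O(r^{-2})$, Step A applies to $f_+$ and $f_-$. We have
\[
\det\dot w_\pm=\pm\big(|\dot f_\pm|^2-|\sigma|^2|f_\pm|^2\big),\qquad
-\det\dot w=\det\dot w_+-\det\dot w_--2\re[\dot w_+,\dot w].
\]
As $a\dot w=U-U_*$, an integration by parts and \eqref{Udot} give
\[
-\int_0^\infty a\re[\dot w_+,\dot w]\,dr=\int_0^\infty\re[w_+,\dot U]\,dr=\int_0^\infty\phi\lambda\re(\bar nf_+)\,dr.
\]
Now $N=\int_0^\infty(W\phi\lambda^2-a\det\dot w)\,dr$. Applying \eqref{index} to $f_\pm$, and recalling that $a=|n|^2/W$, we arrive at
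\[
N\ge\int_0^\infty\mathcal Va\big(|f_+|^2+|f_-|^2\big)\,dr+\int_0^\infty\frac\phi W\,\big|\bar nf_++W\lambda\big|^2\,dr.
\]
Both assertions follow.
\end{proof}

\subsubsection*{{\bf Part 3:} Choosing the comparison geodesics}

An endomorphism $\alpha$ with $[\alpha,\id]=0$ is complex antilinear, so $\det\alpha=-\frac12|\alpha|^2$ in the Hilbert--Schmidt norm. We therefore regard $\Gamma$ as a function of $z$ and $c$, and consider the equation
\begin{equation}\label{CR}
[Dz-\Gamma(z,c),\id]=0\quad\text{on }\Sp.
\end{equation}
The unknowns are a vector field $z\in W^{1,4}$ and a constant $c$ with $\re c>0$. For any solution, Proposition~\ref{flux} and \eqref{split} give
\begin{equation}\label{master}
16\pi E+\int_S\theta_\ell\,dA-\mathcal D=\int_{\Sp}F=\frac{|S|+4\pi|c|^2}R+\int_{\Sp}\big(2N+|Dz-\Gamma|^2\big).
\end{equation}
Together with the next lemma, this identity supplies the a priori estimates needed to solve \eqref{CR}.

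\begin{lemma}[\textbf{Growth in the fiber}]\label{growth}
Suppose that $c$ lies in a compact subset of $\{\re c>0\}$. Then
\[
|\Gamma|\le C(1+|z|^3),\qquad F\le C-C^{-1}|z|^6.
\]
The constant depends only on that subset, on the constant in \eqref{ebound}, and on $\inf\lambda/(1+r)$.
\end{lemma}

\begin{proof}
Put $T_1=1+T=1+\frac12|z|^2$. We have $L\le C$, $r-T\le x\le r$ and $|Y|\le C(1+x)^{-3}$. Hence
\[
\int_0^\infty|Y|\,dr\le CT_1,\qquad|\xi|\le CT_1^2,\qquad|p|\le C\int_0^\infty\frac{1+x+T}{(1+x)^4}\,dx\le CT_1.
\]
Moreover $|\dot n-1|\le C(1+x)^{-3}$, and $|n-r|\le CT_1$ because $1-\dot x\le L^2h$. Writing
\[
U=(\dot n-1)e+(e-r\dot e)+(r-n)\dot e+ivp,
\]
we see that $|U|$, and hence $|U_*|$, is at most $CT_1$. This bounds $\Gamma$ when $|z|\le1$.

When $|z|\ge1$ we have $L\ge C^{-1}$, so the component of $\Gamma$ orthogonal to $v$ is at most $|z||U_*|/L\le C|z|^3$. By \eqref{mean}, the component along $v$ equals
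\[
\frac{\re(\bar v\,IU_*)}{|z|}=\frac{\xi(\infty)-\re(\bar v\,\id)}{|z|},
\]
which is also bounded by $C|z|^3$.

We now estimate $F$. Its terms involving $r_0$ and $De$ are $O(T_1)$. By \eqref{ebound}, we have $\xi=\xi_0+O(T_1)$, where $\xi_0(r)=\int_0^rs\re(\bar Y(s)\,\id)\,ds=O(rT_1)$. Using \eqref{ebound} and \eqref{rules}, we obtain
\[
2\int_0^\infty\xi\wedge\im(\bar Y\dot e)\,dr=2\iint_{s<r}s\re\big(\bar Y(s)Y(r)\big)\,ds\,dr+O(T_1^2).
\]
The main term equals $\int_0^\infty|\int_s^\infty Y\,dr|^2ds$, so it is nonnegative.

Finally, choose $x_1\le C$ such that $L_c^2h\le\frac12$ on $[x_1,\infty)$. This interval contributes at most $C$ to the integral defining $T$, so $x(r)\le x_1$ for $0\le r\le T-C$. On that range $|Y|\ge C^{-1}$, provided $|z|\ge1$. Thus $\int_0^\infty|Y|^2\lambda^2dr\ge C^{-1}T^3-C$, and the bound for $F$ follows.
\end{proof}

\begin{lemma}[\textbf{Existence of a solution}]\label{exist}
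Equation \eqref{CR} has a solution.
\end{lemma}

\begin{proof}
\textbf{Step A.} We deform $\Omega$ to a round light cone. For $0<\tau\le1$, put $s=\tau^{-1}-1$. Let $\Omega_\tau$ be the part of $\Omega$ with $r\ge s$, taken in the metric $\tau^2g$ and with affine parameter $\tau(r-s)$. It is admissible, its Bondi energy is $\tau E$, and its coframe is $e_\tau(r)=\tau e(s+r/\tau)$. Let $\Omega_0$ be the hypersurface of Example~\ref{flat} generated by the unit sphere in $\{t=0\}$, for which $e_0=(1+r)\id$.

The coframe $e_\tau$ satisfies \eqref{ebound} with constant $C\tau$, and $\lambda_\tau/(1+r)$ is bounded below independently of $\tau$. By dominated convergence, the corresponding function $\Gamma_\tau(z,c)$ is continuous on $[0,1]\times T\Sp\times\{\re c>0\}$.

We have $[Dz,\id]=\frac12(\dv z+i\curl z)$, and $\Sp$ carries no nonzero harmonic one-form. By Hodge theory,
\[
\mathcal A:W^{1,4}(T\Sp)\times\Cx\to L^4(\Sp;\Cx),\qquad\mathcal A(z,c)=[Dz,\id]+c,
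\]
is an isomorphism. (This is where we need $c$ to be complex.) The solutions of \eqref{CR} for $\Omega_\tau$ are the fixed points of
\[
\mathcal K_\tau(z,c)=\mathcal A^{-1}\big([\Gamma_\tau(z,c),\id]+c\big)
\]
in $C^0(T\Sp)\times\{\re c>0\}$. Since $W^{1,4}$ embeds compactly in $C^0$, this is a compact homotopy on every set where $z$ is bounded and $c$ stays in a compact subset of the half-plane.

\textbf{Step B.} We bound the fixed points independently of $\tau$. For $\tau>0$, the left side of \eqref{eq:main} for $\Omega_\tau$ equals $\tau(16\pi E+\int_{S_s}\theta_\ell\,dA)$, which is bounded by (A1) and (A2). For $\tau=0$ it equals $8\pi$. The areas of the initial spheres are bounded below. Since $\mathcal D\ge0$ and $N\ge0$, identity \eqref{master} gives $1+|c|^2\le C\re c$. This confines $c$ to a compact subset of the half-plane.

Now Lemma~\ref{growth} and the second equality in \eqref{master} give
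\[
\int_{\Sp}\big(|Dz-\Gamma_\tau|^2+|z|^6\big)\le C.
\]
As $|\Gamma_\tau|\le C(1+|z|^3)$, the field $z$ is bounded in $W^{1,2}$, and hence in $L^{12}$. So $\Gamma_\tau$ is bounded in $L^4$, and the equation bounds $z$ in $W^{1,4}$ and in $C^0$.

\textbf{Step C.} We compute the degree at $\tau=0$. In this case \eqref{master} gives
\[
8\pi\ge\frac{4\pi(1+|c|^2)}{\re c}+\mathcal D,
\]
which forces $c=1$ and $\mathcal D=0$. Since $\zeta=0$ on $\Omega_0$, we get $\dot X=0$. As $X(0)=0$, it follows that $X=0$, $Y=0$ and $z=0$.

For $(z,c)$ near $(0,1)$, we have
\[
U=\big((1+r)\dot n-n\big)\id+ivp=(1-c)\,\id+O(|v|^2)
\]
uniformly in $r$. At $(0,1)$ we have $I=\frac12$, so that $J=2^{-1/2}\,\id$. Hence
\[
\Gamma_0(z,c)=2^{-1/2}(1-c)\,\id+O(|z|^2+|c-1|^2).
\]
Thus $(0,1)$ is the unique fixed point of $\mathcal K_0$. The derivative of $\mathrm{Id}-\mathcal K_0$ there is
\[
(z_1,c_1)\mapsto\mathcal A^{-1}\big([Dz_1,\id]+2^{-1/2}c_1\big),
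\]
which is injective. So this fixed point has Leray--Schauder index $\pm1$. By Step B and the homotopy invariance of the degree, $\mathcal K_1$ has a fixed point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take the solution given by Lemma~\ref{exist}. By \eqref{master} and Lemma~\ref{radial},
\[
16\pi E+\int_S\theta_\ell\,dA\ge\frac{|S|+4\pi|c|^2}R\ge\frac{|S|}R+4\pi R\ge\sqrt{16\pi|S|}.\qedhere
\]
\end{proof}

\section{Rigidity and applications}

\begin{theorem}[\textbf{The case of equality}]\label{rigid}
Suppose that equality holds in Theorem~\ref{main}. Then $G(k,\cdot)=0$ along $\Omega$. Moreover, $\Omega$ has a $C^1$ isometric immersion into the Schwarzschild spacetime of mass $\sqrt{|S|/16\pi}$, which takes $S$ into the horizon and the generators to affinely parametrized null geodesics.
\end{theorem}

\begin{proof}
Equality forces $c=R=\sqrt{|S|/4\pi}$, $\mathcal D=0$, $N=0$ and $Dz=\Gamma$. By Lemma~\ref{radial}, $\phi=0$ and $U=Dv$. In particular $v$ is $C^1$. The covector $G(k,\cdot)$ is nonnegative on a causal cone and vanishes at its interior vector $V+k$, so it is zero.

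Since $\dot U=0$, equation \eqref{Udot} gives $\ddot e=O(r^{-4})$, and so $\dot e=\id+O(r^{-3})$. Letting $r\to\infty$ in $U=Dv$, we find
\begin{equation}\label{jacobi}
\ddot e=\frac{3Rv^2}{2\varrho^5}\,\bar e,\qquad e=\varrho\,\id+Dv+o(1).
\end{equation}
As $e\dot e^{-1}$ is symmetric for large $r$, so is $Dv$. Hence $v$ is the gradient of a function $u_\infty$ on $\Sp$.

Here $W=1-R/\varrho$, so the Schwarzschild metric of mass $R/2$ is $-W\,du^2+2\,du\,d\varrho+\varrho^2\mathring\gamma$. For $\omega\in\Sp$, the curve
\[
r\mapsto\Big(u_\infty(\omega)+\int_r^\infty\frac{L^2\,dr}{\varrho^2(1+\dot\varrho)},\ \ \varrho,\ \ \exp_\omega\Big(v\int_r^\infty\frac{dr}{\varrho^2}\Big)\Big)
\]
is an affinely parametrized null geodesic which starts on the horizon. Varying $\omega$ produces Jacobi fields. Their inner product with the tangent of the geodesic is constant in $r$, and tends to $du_\infty-\mathring\gamma(v,\cdot)=0$. So the geodesics sweep out a null hypersurface, provided the map is an immersion.

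Let $\tilde e$ record these Jacobi fields in a parallel orthonormal frame of the orthogonal complement of the tangent, modulo the tangent. We identify this plane with $T_\omega\Sp$ at infinity. The formula for the curve gives $\tilde e=\varrho\,\id+Dv+o(1)$. In the direction normal to the orbital plane, rotations give the Jacobi fields $\varrho\sin\vartheta$ with $\dot\vartheta=L/\varrho^2$. These solve $\ddot f=-\frac32RL^2\varrho^{-5}f$. By reflection symmetry and Ricci flatness, the other direction has the opposite coefficient. Thus $\tilde e$ also satisfies \eqref{jacobi}.

The difference $e-\tilde e$ tends to zero and solves a linear equation with potential $O(r^{-5})$, so it vanishes. Therefore the map is an immersion and induces the metric $\gamma$.
\end{proof}

\begin{corollary}[\textbf{Null Penrose inequality}]\label{penrose}
If $\Omega$ is admissible and $\theta_\ell\le0$ on $S$, then
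\[
E\ge\sqrt{\frac{|S|}{16\pi}}.
\]
In the case of equality, $\theta_\ell=0$ on $S$ and the conclusions of Theorem~\ref{rigid} hold.
\end{corollary}

This is immediate from Theorems~\ref{main} and~\ref{rigid}. The hypothesis $\theta_\ell\le0$ does not depend on the scaling of $k$. When $\Omega$ ends at a smooth cut of null infinity, the bound therefore holds for every observer. It then holds for the Bondi mass, which is the infimum of the energies.

\begin{corollary}[\textbf{Penrose's inequality for collapsing shells}]\label{shell}
Let $S\subset\R^{3,1}$ be a closed connected spacelike surface with a null normal $k$ such that $\IP k{\partial_t}=1$ and $\chi>0$. Then
\[
\int_S\theta_\ell\,dA=\int_S(1+|\nabla t|^2)\,\theta\,dA\ge\sqrt{16\pi|S|}.
\]
Equality holds if and only if $S$ is a round sphere in a hyperplane $t=\mathrm{const}$.
\end{corollary}

\begin{proof}
The inequality follows from Theorem~\ref{main}, Example~\ref{flat} and \eqref{flatformula}. Suppose that equality holds. In flat spacetime $\ddot e=0$, so \eqref{jacobi} gives $v=0$ and $e=(r+R)\,\id$. Then $\mathcal D=0$ gives $\zeta=0$, and so $\nabla_Zk=Z/R$ on $S$. Hence the position vector minus $Rk$ is constant on $S$, which is the claim. The converse is a direct computation.
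\end{proof}

In the Schwarzschild spacetime, every smooth cut of null infinity has Bondi energy equal to the mass parameter, for the static observer. Theorem~\ref{main} thus gives the inequality conjectured in \cite{BW}.

\begin{corollary}[\textbf{Shells around a black hole}]\label{bw}
Let $S$ be a spacelike sphere in the Schwarzschild spacetime of mass $m$. Suppose that its past outward null hypersurface is smooth and ends at a smooth cut of past null infinity, and normalize $k$ by $\IP k{\partial_t}=1$. Then
\[
16\pi m+\int_S\theta_\ell\,dA\ge\sqrt{16\pi|S|}.
\]
\end{corollary}

\end{document}
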